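# Non-self-dual Yang–Mills connections of every charge on the four-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $SU(2)$ bundle over the round four-sphere carries smooth non-self-dual Yang–Mills connections of arbitrarily large energy. This settles the case $c_2=\pm1$, left open by Sadun and Segert in 1991, and gives infinitely many critical values on every bundle. The solutions consist of a self-dual and an anti-self-dual monopole, wound along two torus knots that are in equilibrium with each other.

## 1. Introduction

Identify $\mathfrak{su}(2)$ with $(\mathbb R^3,\times)$. An $SU(2)$ connection over $S^4$ is then the same as a metric connection on an oriented Euclidean bundle $V$ of rank three. The bundle is classified by its *charge*

$$k(V)=-c_2=\frac1{16\pi^2}\big(\|F^+\|_2^2-\|F^-\|_2^2\big)\in\mathbb Z .$$

Connections with $F^+=0$ or $F^-=0$ are *instantons*. They minimize the energy $\|F\|_2^2$, and so solve the Yang–Mills equation $d_A^*F_A=0$. We call any other solution *non-self-dual*.

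### Known results

Whether non-self-dual solutions exist on the round $S^4$ was a basic early question in gauge theory.

* Bourguignon and Lawson [BL] proved that weakly stable $SU(2)$ solutions are instantons.
* Sibner, Sibner and Uhlenbeck [SSU] found infinitely many non-self-dual solutions of charge $0$.
* Sadun and Segert [SS1, SS2], using a symmetry introduced by Bor and Montgomery [BM], found one of charge $(i^2-j^2)/8$ for each pair of odd integers $i,j\ge3$. See also [Bo, Pa]. This gives every charge **except $\pm1$**. Each nonzero charge arises from only finitely many pairs.

The restriction $k\ne\pm1$ still appears in accounts from 2026 [GX]. Recent work has produced energy gaps and obstructions to gluing instantons to anti-instantons [GKS, Y, WY]. To my knowledge, no non-self-dual solution of charge $\pm1$ was known, and no nontrivial $SU(2)$ bundle over the round $S^4$ was known to have infinitely many critical values.

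### New results

**Theorem A.** *For every $k\in\mathbb Z$, including $k=\pm1$, the $SU(2)$ bundle of charge $k$ over the round $S^4$ carries smooth non-self-dual Yang–Mills connections of arbitrarily large energy.*

This follows by taking $n_+=n_-+k$ in the next theorem, which prescribes the two halves of the energy independently.

**Theorem B.** *Fix an integer $p\ge2$ and a number $\Lambda>1$. There are constants $n_0,C$ such that, for all integers $n_\pm\ge n_0$ with $\Lambda^{-1}\le n_+/n_-\le\Lambda$, there is a smooth $SU(2)$ Yang–Mills connection on the round $S^4$ of charge $n_+-n_-$ with*

$$\Big|\frac{\|F^\pm\|_2^2}{16\pi^2}-n_\pm\Big|\le C .$$

*As $n_\pm\to\infty$, the measures $|F^\pm|^2d\mathrm{vol}/\|F^\pm\|_2^2$ subconverge to normalized arclength on two disjoint curves. Each curve is a $(p,p+1)$ torus knot in a round three-sphere.*

By conformal invariance these are also finite-action solutions on $\mathbb R^4$. The constant $n_0$ is not effective, and we do not identify the non-self-dual solution of least energy in charge one.

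### Method

Circle-invariant Yang–Mills connections are the critical points of the cone Yang–Mills functional of Tseng and Zhou [TZ]. At small scales their duality equation becomes the Bogomolny equation. We choose a circle action on $S^4$ whose generic orbits are torus knots. We place a heavy self-dual monopole on one orbit and a heavy anti-self-dual monopole on another. The proof then rests on two points.

1. Away from the knots the field is abelian. The forces vanish when each knot lies in the zero set of the field of the other. Such a position exists and has nonzero degree (§3).
2. We keep only a subgroup $\mathbb Z_N$ of the circle. The phases of the monopoles may then wind $m_+$ and $m_-$ times, subject only to $m_++m_-=N$. The charge is $m_+-m_-$ plus a constant, so it can be chosen freely (§4, §8).

The idea that a monopole loop with winding phase carries instanton number goes back to Taubes [T2]. It underlies the constituent monopoles of calorons [LY, KvB], which Foscolo and Ross [FR] glued rigorously in the instanton case. Solutions of the Yamabe equation concentrating along circles were built in [DMPP]. The stress-energy tensor is used to obtain balancing conditions in [Y].

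Apart from standard elliptic theory, the only result we quote is the classical nondegeneracy of the charge one monopole, stated in §2.

**Notation.** We write $F_{A+\alpha}=F_A+d_A\alpha+\frac12[\alpha\wedge\alpha]$, and $(\cdot,\cdot)$ for the $L^2$ product. By the Weitzenböck formula, the gauge-fixed Hessian is

$$\begin{aligned}Q_A(\alpha)&=\|d_A\alpha\|_2^2+\|d_A^*\alpha\|_2^2+(F_A,[\alpha\wedge\alpha])\\&=\|\nabla_A\alpha\|_2^2+\int\mathrm{Ric}(\alpha,\alpha)+2(F_A,[\alpha\wedge\alpha]).\end{aligned}\tag{1.1}$$

Fix a smooth $\beta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

## 2. The monopole

Give $\mathbb R^3\times\mathbb R$ coordinates $(y,t)$, the flat metric and the orientation $dt\,dy_1dy_2dy_3$. Put $r=|y|$ and $n=y/r$. On the trivial $\mathbb R^3$ bundle, the Prasad–Sommerfield monopole and the Dirac monopole of mass $m$ are

$$M_m=-\Big(1-\frac{mr}{\sinh mr}\Big)n\times dn+\Big(m\coth mr-\frac1r\Big)n\,dt,$$

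$$D_m=-n\times dn+\Big(m-\frac1r\Big)n\,dt .$$

The connection $M_m$ is smooth and self-dual, and it is a rescaling of $M_1$. The section $n$ is parallel for $D_m$, and

$$F_{D_m}=f_0\,n,\qquad f_0=(1+*)\frac{dr\wedge dt}{r^2}.$$

From the formulas, $|F_{M_m}|\le C(m^{-1}+r)^{-2}$. Where $mr$ is bounded below,

$$m|M_m-D_m|+|\nabla_{D_m}(M_m-D_m)|\le Cm^2e^{-mr/2}.\tag{2.1}$$

Write $\bar y=(y_1,y_2,-y_3)$. The bundle involution $\tau_0(y,t,v)=(\bar y,-t,-\bar v)$ preserves $M_m$ and $D_m$, and sends the section $n$ to $-n$. The gauge transformation

$$g_m=\exp(-mt\,n\times)$$

commutes with $\tau_0$ and carries $D_0$ to $D_m$. It is $2\pi$-periodic in $t$ when $m\in\mathbb Z$.

Let $\mathcal D=d_{M_1}^*\oplus\sqrt2\,d_{M_1}^-$. We use the following result of Taubes [T1]; see also [AH, Ch. 3].

> The space of $t$-independent solutions of $\mathcal D\alpha=0$ in $L^2(\mathbb R^3)$ has dimension four.

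This space is the tangent space of the charge one monopole moduli space. It is spanned by $Z_j=\iota_{\partial/\partial y_j}F_{M_1}$ for $j=1,2,3$ and by $Z_4=\iota_{\partial/\partial t}F_{M_1}$. Under $\tau_0$, the forms $Z_1,Z_2$ are even and $Z_3,Z_4$ are odd.

**Lemma 2.1.** *Let $0<T<2\pi$. Let $\alpha$ be an $\mathbb R^3$-valued one-form on $\mathbb R^3\times\mathbb R/T\mathbb Z$ with $\nabla_{M_1}\alpha\in L^2$ and $\alpha/r\in L^2$. Then $Q_{M_1}(\alpha)\ge0$. If equality holds and $\alpha$ is $\tau_0$-invariant, then $\alpha\in\mathrm{span}(Z_1,Z_2)$.*

*Proof.* Self-duality gives $Q_{M_1}(\alpha)=\|\mathcal D\alpha\|_2^2$ for compactly supported $\alpha$. The cutoffs $\beta(r/R)$ extend this identity to the given class.

Suppose $\mathcal D\alpha=0$, and expand $\alpha=\sum\alpha_\nu(y)e^{i\nu t}$. Every nonzero frequency has $|\nu|\ge2\pi/T>1$. Let $\Phi=(\coth r-1/r)n$, so that $|\Phi|<1$. On the $\nu$-th mode, $\nabla_t=i\nu+\Phi\times$ is bounded below by $|\nu|-1$. Hence $\alpha_\nu\in H^1(\mathbb R^3)$ for $\nu\ne0$.

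For any real $\nu$ with $|\nu|>1$, let $\mathcal D_\nu$ be the operator induced on that mode. Since $F_{M_1}^-=0$,

$$\mathcal D_\nu\mathcal D_\nu^*=\nabla^*\nabla\ge(|\nu|-1)^2,$$

so this operator is invertible from $H^2$ to $L^2$. Thus $1-\mathcal D_\nu^*(\mathcal D_\nu\mathcal D_\nu^*)^{-1}\mathcal D_\nu$ is a norm-continuous family of projections of $H^1$ onto $\ker\mathcal D_\nu$. These projections vanish for large $|\nu|$ by (1.1), because $F_{M_1}$ is bounded. A nonzero projection has norm at least one, so they vanish for all $|\nu|>1$. Therefore $\alpha$ is independent of $t$.

It remains to show $\alpha\in L^2(\mathbb R^3)$. We know that $\Phi\times\alpha=\nabla_t\alpha\in L^2$, so it suffices to treat the scalar one-form $u=\langle\alpha,\Phi\rangle$. Let $\mathcal D^0$ be the untwisted version of $\mathcal D$. Then

$$|\mathcal D^0u|\le C|\nabla\Phi||\alpha|\le Cr^{-2}|\alpha| .$$

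By Hardy's inequality, $\mathcal D^0u\in\dot H^{-1}(\mathbb R^3)$. The Fourier transform gives $u'\in L^2$ with $\mathcal D^0u'=\mathcal D^0u$. Now $u-u'$ is harmonic and $(u-u')/(1+r)\in L^2$, so $u=u'$ by the mean value inequality. The quoted result and $\tau_0$-invariance finish the proof. ∎

## 3. Two knots in equilibrium

Write $S^4=\mathbb C^2\cup\{\infty\}$, with the unit round metric $g$. Fix $p\ge2$ and put $q=p+1$. The maps

$$R_t(z_1,z_2)=(e^{ipt}z_1,e^{-iqt}z_2),\qquad\tau(z)=\bar z$$

generate a group $O(2)$ of orientation-preserving isometries. Let $K$ be the generator of $R_t$.

### 3.1 The field of one knot

For $x\in(0,1)$ put $a=\sqrt x$, $b=\sqrt{1-x}$ and $\gamma_x(s)=-R_s(a,b)$. This is a free orbit, and a $(p,q)$ torus knot in the unit sphere. Using the Euclidean metric to identify vectors with covectors, define

$$f_x(z)=\frac2\pi(1+*)\int_0^{2\pi}\frac{(z-\gamma_x)\wedge\dot\gamma_x}{|z-\gamma_x|^4}\,ds=-\frac1\pi(1+*)\,d\int_0^{2\pi}\frac{\dot\gamma_x\,ds}{|z-\gamma_x|^2}.\tag{3.1}$$

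The last integral is a coclosed harmonic one-form off the knot. Hence $f_x$ is closed and self-dual there. Since $\int\dot\gamma_x=0$, we have $f_x=O(|z|^{-4})$. So $f_x$ is bounded near $\infty$ in the round metric, and it extends smoothly across that point. Also $R_t^*f_x=f_x$ and $\tau^*f_x=-f_x$.

Let $e_1,e_2$ be the standard basis of $\mathbb R^2\subset\mathbb C^2$. Let $e_3\in i\mathbb R^2$ be a unit vector orthogonal to $\dot\gamma_x(0)$. We choose its sign so that the tubular chart

$$\Psi_x(y,t)=R_t\Big(\gamma_x(0)+|\dot\gamma_x(0)|\sum_jy_je_j\Big)$$

preserves orientation. In this chart $K=\partial_t$ and $\tau(y,t)=(\bar y,-t)$. Moreover

$$\Psi_x^*f_x=f_0+O(r^{-1}).\tag{3.2}$$

To see this, take $z=\Psi_x(y,0)$ and $|s|\le\pi$. Then $|z-\gamma_x(s)|\ge c(r+|s|)$. Replacing $\gamma_x$ by its tangent line changes the first integrand in (3.1) by $O((r+|s|)^{-2})$, and the integral over the whole tangent line gives $f_0$. The same comparison shows that each $y$-derivative of the error costs a factor $r^{-1}$, while $x$-derivatives cost nothing.

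### 3.2 The pair

The parameters are $\xi=(x,x',\lambda)\in(0,1)^3$. Write $a'=\sqrt{x'}$ and $b'=\sqrt{1-x'}$. The map $I(z)=-\lambda z/|z|^2$ is an orientation-reversing conformal involution commuting with $O(2)$. Set

$$\gamma_+=\gamma_x,\quad\Psi_+=\Psi_x,\quad f_+=f_x,$$

$$\gamma_-=I\circ\gamma_{x'},\quad\Psi_-=I\circ\Psi_{x'},\quad f_-=-I^*f_{x'} .$$

The knots lie in the spheres of radius $1$ and $\lambda$. Their base points are $z_+=-(a,b)$ and $z_-=\lambda(a',b')$. The form $f=f_++f_-$ is closed and coclosed on $U=S^4\setminus(\gamma_+\cup\gamma_-)$. Its self-dual and anti-self-dual parts are $f_+$ and $f_-$, and

$$\Psi_\pm^*f=\pm f_0+O(r^{-1}).\tag{3.3}$$

At $z_-$ take the basis $u_1=(pa',-qb')$, $u_2=(qb',pa')$ of $\mathbb R^2$. At $z_+$ let $u_3\in\mathbb R^2$ be the image under $dI$ of the vector $(pa,-qb)$ based at $I(z_+)=\lambda(a,b)$. Since $(pa,-qb)$ is not radial, neither is $u_3$. Define the *balancing map*

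$$\Theta(\xi)=\big(f_+(u_1,K),\ f_+(u_2,K),\ f_-(u_3,K)\big).$$

**Proposition 3.1.** *There is a closed box $\Xi\subset(0,1)^3$ such that $\Theta\neq0$ on $\partial\Xi$ and $\deg(\Theta,\Xi,0)=\pm1$.*

*Proof.* **Step 1: formulas.** Put

$$G=|z_--\gamma_+(s)|^2=1+\lambda^2+2\lambda(aa'\cos ps+bb'\cos qs),$$

$$J_1(x,x',\lambda)=\int_0^{2\pi}\frac{pa^2-qb^2+\lambda(paa'\cos ps-qbb'\cos qs)}{G^2}\,ds,$$

$$J_2(x,x',\lambda)=\int_0^{2\pi}\frac{(p+q)ab\cos s+\lambda(pab'\cos ps+qba'\cos qs)}{G^2}\,ds .$$

Let $\omega$ be the Kähler form and $\Omega=dz_1\wedge dz_2$. Pair (3.1) with $\omega$, $\mathrm{Re}\,\Omega$ and $\mathrm{Im}\,\Omega$. The integrand for $\mathrm{Re}\,\Omega$ is odd in $s$, and the other two give

$$f_+(z_-)=\frac2\pi\big(-J_1\,\omega+J_2\,\mathrm{Im}\,\Omega\big).$$

Since $K(z_-)=i\lambda u_1$, we get $f_+(u_j,K)=-\frac{2\lambda}\pi|u_j|^2J_j$ for $j=1,2$. Applying $I$ shows that $f_-(u_3,K)$ is a positive multiple of $J_1(x',x,\lambda)$. Furthermore

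$$J_0:=J_1(x,x',\lambda)-J_1(x',x,\lambda)=(p+q)(x-x')\int_0^{2\pi}G^{-2}ds.\tag{3.4}$$

It therefore suffices to prove the proposition for the map $(J_0,J_1,J_2)$.

On the diagonal $x=x'$ we have $J_1=P_1$ and $J_2=abP_2$, where

$$P_1(x,\lambda)=\int_0^{2\pi}\frac{pa^2(1+\lambda\cos ps)-qb^2(1+\lambda\cos qs)}{G^2}\,ds,$$

$$P_2(x,\lambda)=\int_0^{2\pi}\frac{(p+q)\cos s+\lambda(p\cos ps+q\cos qs)}{G^2}\,ds .$$

The equations $\cos ps=\cos qs=-1$ have no common solution. So $P_1,P_2$ are continuous on $[0,1]^2$ away from the corners $(0,1)$ and $(1,1)$.

**Step 2: small $\lambda$.** With $h=a^2\cos ps+b^2\cos qs$,

$$G^{-2}=1-4\lambda h+\lambda^2(12h^2-2)+O(\lambda^3).$$

Because $p\ge2$ and $q=p+1$, the function $h\cos s$ has mean $0$ and $h^2\cos s$ has mean $a^2b^2/2$. Hence, uniformly in $x$,

$$\frac{P_1}{2\pi}=pa^2-qb^2+O(\lambda),\qquad\frac{P_2}{2\pi}=\lambda^2\big[6(p+q)a^2b^2-2(pa^2+qb^2)\big]+O(\lambda^3).$$

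When $pa^2=qb^2$, the bracket equals $2pq/(p+q)>0$. So for a small $\lambda_0>0$,

$$P_1(x,\lambda_0)=0\ \Longrightarrow\ P_2(x,\lambda_0)>0.\tag{3.5}$$

**Step 3: $\lambda$ near $1$.** For $\lambda=1$ and $0<x<1$ we claim that

$$(pa^2-qb^2)P_1+(p+q)a^2b^2P_2=-a^2b^2\int_0^{2\pi}\frac{(p+q)^2\sin^2\frac s2-\sin^2\frac{(p+q)s}2}{G^2}\,ds.\tag{3.6}$$

The numerator of the integrand on the left is

$$(pa^2-qb^2)^2+p^2a^2\cos ps+q^2b^2\cos qs+(p+q)^2a^2b^2\cos s .$$

On the other hand,

$$\begin{aligned}G^2\frac d{ds}\,\frac{pa^2\sin ps+qb^2\sin qs}{2G}={}&p^2a^4+q^2b^4+p^2a^2\cos ps+q^2b^2\cos qs\\&+\tfrac12a^2b^2\big[(p+q)^2\cos s+\cos(p+q)s\big].\end{aligned}$$

Subtracting, and using $4pq=(p+q)^2-1$, proves (3.6). Its right side is negative, since $|\sin j\theta|<j|\sin\theta|$ almost everywhere for integers $j\ge2$. Thus $P_1(x,1)=0$ implies $P_2(x,1)<0$.

Next consider the corners. At $(x,\lambda)=(1,1)$, the function $G$ vanishes exactly where $\cos ps=-1$. There $\cos qs=-\cos s$, so the numerator of $P_2$ equals $p(\cos s-1)<0$. At $(0,1)$, it vanishes exactly where $\cos qs=-1$, and the numerator equals $q(\cos s-1)<0$. By Fatou's lemma, $P_2\to-\infty$ at both corners. Compactness now gives $\lambda_1\in(\lambda_0,1)$ with

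$$P_1(x,\lambda_1)=0\ \Longrightarrow\ P_2(x,\lambda_1)<0.\tag{3.7}$$

**Step 4: the degree.** For $\lambda<1$ we have $P_1(0,\lambda)<0<P_1(1,\lambda)$. Choose $\epsilon>0$ so small that these signs persist on the two corresponding sides of the rectangle $[\epsilon,1-\epsilon]\times[\lambda_0,\lambda_1]$. Together with (3.5) and (3.7), this shows that $(P_1,P_2)$ is nonzero on the boundary of the rectangle and has winding number $\pm1$.

Let $\Xi=[\epsilon,1-\epsilon]^2\times[\lambda_0,\lambda_1]$. By (3.4), the linear homotopy from $(J_0,J_1,J_2)$ to $(x-x',P_1(x,\lambda),P_2(x,\lambda))$ has no zero on $\partial\Xi$. Neither does the linear homotopy from that map to $(\frac12-x',P_1,P_2)$. The last map is a product, of degree $\pm1$. ∎

## 4. The bundle and the approximate solution

From now on $\xi\in\Xi$, and $m_\pm$ are positive integers with $(2\Lambda)^{-1}\le m_+/m_-\le2\Lambda$. We put

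$$N=m_++m_-,\qquad\delta=N^{-1/2},\qquad\varepsilon_N=N^{-1/4}\log N,$$

and take $N$ large. Constants $c,C>0$, and all limits as $N\to\infty$, are uniform in $\xi$ and $m_\pm$.

Fix a small $r_0$ so that the tubes $U_\pm=\Psi_\pm\{r\le3r_0\}$ are embedded and disjoint for all $\xi$. On them

$$\Psi_\pm^*g=\ell_\pm^2(dy^2+dt^2)+O(r),\tag{4.1}$$

where $\ell_\pm=\ell_\pm(\xi)>0$. The chart $\Psi_-$ reverses orientation. Let $\rho=\min(r,r_0)$ on the tubes and $\rho=r_0$ elsewhere.

### 4.1 The abelian connection

The set $U$ is simply connected, and $H_2(U)$ is generated by two linking spheres. By (3.3), the periods of $f$ on these spheres are $\mp4\pi$. So there is a Hermitian line bundle $L\to U$ with a connection of curvature $if$.

We use the path model of $L$, as in [TZ, §4]. A point of $L$ is a pair $(\kappa,w)$, where $\kappa$ is a path in $U$ starting at $0$ and $w\in\mathbb C$. We identify $(\kappa,w)$ with $(\kappa',e^{-i\int_\Sigma f}w)$ when $\partial\Sigma=\kappa-\kappa'$. The formulas

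$$R_t(\kappa,w)=(R_t\kappa,w),\qquad\tau(\kappa,w)=(\tau\kappa,\bar w)$$

lift the action of $O(2)$ and preserve the connection. All of this depends smoothly on $\xi$.

Let $V_0=\mathbb R\sigma\oplus L$, where $\sigma$ is a parallel unit section, oriented so that $\sigma\times$ is multiplication by $i$ on $L$. Let $R_t\sigma=\sigma$ and $\tau\sigma=-\sigma$. The resulting connection $A_0$ is $O(2)$-invariant. It has curvature $f\sigma$, so it is Yang–Mills on $U$.

**Lemma 4.1.** *Over $U_\pm\setminus\gamma_\pm$ there are oriented orthogonal trivializations $j_\pm$ of $V_0$, smooth in $\xi$, in which $\sigma=\pm n$, the circle acts by translation in $t$, and $\tau$ acts by $\tau_0$. In these trivializations*

$$A_0=D_0+\eta_\pm n,\qquad|\eta_\pm|\le C|\log r|,\qquad|d\eta_\pm|\le C/r,$$

*where $\eta_\pm$ are $t$-independent real one-forms.*

*Proof.* The form $\pm f-f_0$ is closed and independent of $t$. Write it as $\varphi+du\wedge dt$, where $\varphi$ is a closed two-form on the punctured three-ball and $u$ has mean zero on $r=r_0$. By (3.3), $|\varphi|+|du|\le C/r$. Hence

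$$\eta=\int_0^1s\,\iota_y\varphi(sy)\,ds+u\,dt$$

satisfies $d\eta=\pm f-f_0$, $|\eta|\le C|\log r|$ and $\tau^*\eta=-\eta$.

Give $n^\perp$ the complex structure $n\times$ and the connection $D_0+\eta n$. It has the same curvature as $L$ on $U_+$, and as $\bar L$ on $U_-$. The punctured slice $t=0$ is simply connected, so over it there is a parallel unitary isomorphism between the two line bundles. This isomorphism is unique up to a constant phase, and exactly two choices commute with $\tau$. Since $\Xi$ is simply connected, we can choose one smoothly in $\xi$.

Extend the isomorphism by the circle action and send $\sigma$ to $\pm n$. The two connections now differ by a closed invariant one-form vanishing on the slice. This is a constant multiple of $dt$, which we absorb into $\eta$. ∎

### 4.2 Gluing

Define $V\to S^4$ by attaching the trivial $\mathbb R^3$ bundle over $U_\pm$ to $V_0$ by the map $g_{m_\pm}\circ j_\pm$. In the new trivializations, $A_0=D_{m_\pm}+\eta_\pm n$.

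Translation by $s$ on the trivial bundle over $U_\pm$ corresponds to $\exp(\pm m_\pm s\,\sigma\times)R_s$ on $V_0$. These two lifts agree when $s\in\frac{2\pi}N\mathbb Z$, because $m_+\equiv-m_-\pmod N$. The gluing maps also commute with $\tau$. Hence the dihedral group

$$\Gamma=\langle R_{2\pi/N},\tau\rangle$$

acts on $V$.

Define a smooth $\Gamma$-invariant connection $A$ by setting $A=A_0$ outside the tubes and

$$A=D_{m_\pm}+\beta(r/\delta)(M_{m_\pm}-D_{m_\pm})+\big(1-\beta(r/\delta)\big)\eta_\pm n\quad\text{on }U_\pm.\tag{4.2}$$

Thus $A=M_{m_\pm}$ for $r\le\delta$, and $A=A_0$ for $\rho\ge2\delta$.

For fixed $m_\pm$, the bundles $V$ form a smooth $\Gamma$-bundle over $\Xi\times S^4$. Parallel transport along rays in $\Xi$, using an invariant connection, identifies them with one fixed $\Gamma$-bundle. Continuity in $\xi$ refers to this identification.

**Lemma 4.2.** *Let $\perp$ denote the component orthogonal to $\sigma$. Then:*

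1. $|F_A|\le C(N^{-1}+\rho)^{-2}$.
2. $\|F_A^\mp\|_{L^2(U_\pm\cap\{r\le4\delta\})}\le C\varepsilon_N$.
3. *On $\{\rho\ge1/N\}$ we have $|A-A_0|\le C/\rho$ and $|F_A^\perp|\le CN^2e^{-cN\rho}$.*

*Proof.* By (2.1) and Lemma 4.1, $|F_A-F_{M_{m_\pm}}|\le C\delta^{-1}\log N$ on $\delta\le r\le4\delta$. With the bounds on $F_{M_m}$ and $f$, this gives (1).

By (4.1), $|F_{M_{m_\pm}}^\mp|\le Cr|F_{M_{m_\pm}}|\le C/r$ for the metric and orientation of $S^4$. Both errors have $L^2$ norm at most $C\delta^{1/2}\log N$ on $r\le4\delta$. This gives (2).

Finally, $A-A_0=\beta(r/\delta)(M_{m_\pm}-D_{m_\pm}-\eta_\pm n)$, and $\sigma$ is parallel for $A_0-\beta(r/\delta)\eta_\pm n$. So (3) follows from (2.1) and Lemma 4.1. ∎

Let $\mathcal H$ be the space of $\Gamma$-invariant $V$-valued one-forms of class $H^1$, with norm

$$\|\alpha\|^2=\|\nabla_A\alpha\|_2^2+3\|\alpha\|_2^2 .$$

Kato's inequality, combined with the Sobolev inequality and Hardy's inequality in codimension three, gives

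$$\|\alpha\|_4+\|\alpha/\rho\|_2\le C\|\alpha\|.\tag{4.3}$$

The form $d_A^*F_A$ is supported in $\rho\le2\delta$. For $v\in\mathcal H$ put $v_\pm=\beta(r/2\delta)v$ on $U_\pm$. The Bianchi identity gives

$$(F_A,d_Av)=\sum_\pm(F_A,d_Av_\pm)=2\sum_\pm(F_A^\mp,d_Av_\pm).$$

By Lemma 4.2(2) and (4.3), we conclude that

$$|(F_A,d_Av)|\le C\varepsilon_N\|v\|.\tag{4.4}$$

## 5. The linear estimate

For $\mu=(\mu_+,\mu_-)\in\mathbb R^2\times\mathbb R^2$, regard $\mu_\pm$ as a constant combination of $\partial_{y_1},\partial_{y_2}$ on $U_\pm$. Put

$$Y_\mu=\sum_\pm\beta(m_\pm r)\,\iota_{\mu_\pm}F_A\in\mathcal H,\qquad\mathcal H_0=\{\alpha\in\mathcal H:(\alpha,Y_\mu)=0\text{ for all }\mu\}.$$

On the support of $Y_\mu$ we have $A=M_{m_\pm}$. Scaling therefore gives

$$\|Y_\mu\|_2^2\le CN|\mu|^2,\qquad\sum_\pm\int_{U_\pm}\langle Y_\mu,\iota_{\mu_\pm}F_A\rangle\ge cN|\mu|^2.\tag{5.1}$$

By (1.1), $Q_A(\alpha)=\|\alpha\|^2+2(F_A,[\alpha\wedge\alpha])$. This form is uniformly bounded on $\mathcal H$, by Lemma 4.2(1) and (4.3).

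**Proposition 5.1.** *For large $N$, $Q_A(\alpha)\ge c\|\alpha\|^2$ for all $\alpha\in\mathcal H_0$.*

*Proof.* **Step 1: the curvature term is small outside the cores.** Regard $\alpha^\perp$ as an $L$-valued form. Decompose it into Fourier modes under the circle action of §4.1, whose generator we denote by $\mathcal L_K$. By $\Gamma$-invariance, only eigenvalues $i\nu$ with $\nu\equiv m_+\pmod N$ occur. These satisfy $|\nu|\ge\min(m_+,m_-)\ge cN$.

By Lemma 4.1, $\mathcal L_K$ differs from $\nabla_{A_0}$ in the direction $K$ by an endomorphism of size $O(1/\rho)$. Using Lemma 4.2(3) and (4.3) on the invariant set $\{\rho\ge1/N\}$, we get

$$cN\|\alpha^\perp\|_{L^2(\rho\ge1/N)}\le\|\mathcal L_K\alpha^\perp\|_{L^2(\rho\ge1/N)}\le C\|\alpha\| .$$

The $\sigma$-component of $[\alpha\wedge\alpha]$ involves only $\alpha^\perp$. Hence, for $R\ge1$,

$$\int_{\rho\ge R/N}|\langle F_A,[\alpha\wedge\alpha]\rangle|\le C\int_{\rho\ge R/N}\Big(\frac{|\alpha^\perp|^2}{\rho^2}+N^2e^{-cN\rho}|\alpha|^2\Big)\le\frac C{R^2}\|\alpha\|^2.\tag{5.2}$$

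**Step 2: blow-up.** Suppose the proposition fails. Then there is a sequence with $N\to\infty$, $\alpha\in\mathcal H_0$, $\|\alpha\|=1$ and $\limsup Q_A(\alpha)\le0$. Pass to a subsequence along which $\xi$ converges and $2\pi m_\pm/N\to T_\pm$. The bound on $m_+/m_-$ gives $0<T_\pm<2\pi$.

Pull back $\sqrt N\,\alpha$ by the map $(y,t)\mapsto\Psi_\pm(y/m_\pm,t/m_\pm)$. The result has period $2\pi m_\pm/N$ in $t$. On compact sets the connection becomes $M_1$, and the metric, after multiplication by a constant, converges smoothly to the flat one. The integrals of $|\nabla\alpha|^2$ and $\langle F,[\alpha\wedge\alpha]\rangle$ are scale invariant. The factor $\sqrt N$ makes their values over one period equal to the original values over the tube.

By (4.3), a subsequence of the rescaled forms converges weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The limits $\alpha_\pm$ are $\tau_0$-invariant forms on $\mathbb R^3\times\mathbb R/T_\pm\mathbb Z$. They satisfy

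$$\sum_\pm\|\nabla_{M_1}\alpha_\pm\|_2^2\le1,\qquad\alpha_\pm/r\in L^2,\qquad\int\beta(r)\langle\alpha_\pm,Z_j\rangle=0\quad(j=1,2).$$

By (5.2), the curvature term passes to the limit. Thus

$$0\ge1+2\sum_\pm(F_{M_1},[\alpha_\pm\wedge\alpha_\pm])=\Big(1-\sum_\pm\|\nabla_{M_1}\alpha_\pm\|_2^2\Big)+\sum_\pm Q_{M_1}(\alpha_\pm).$$

All three terms on the right are nonnegative, so they vanish. Lemma 2.1 gives $\alpha_\pm\in\mathrm{span}(Z_1,Z_2)$, and the orthogonality conditions then give $\alpha_\pm=0$. The inequality now reads $0\ge1$, a contradiction. ∎

## 6. Solving the equation up to four multipliers

**Proposition 6.1.** *For large $N$ and each $\xi\in\Xi$ there is a smooth $\alpha\in\mathcal H_0$, with $\|\alpha\|\le C\varepsilon_N$, such that $B=A+\alpha$ satisfies*

$$d_B^*F_B+d_Bd_B^*\alpha=Y_\mu\tag{6.1}$$

*for some $\mu$. The form $\alpha$ depends continuously on $\xi$ in $H^1$.*

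*Proof.* We solve

$$(F_B,d_Bv)+(d_B^*\alpha,d_B^*v)=0\qquad\text{for all }v\in\mathcal H_0.\tag{6.2}$$

Since $d_B^*\alpha=d_A^*\alpha$, the left side equals

$$(F_A,d_Av)+Q_A(\alpha,v)+\mathcal R(\alpha)(v).$$

Here $\mathcal R$ is a sum of integrals of universal contractions of $\alpha\otimes\nabla_A\alpha\otimes v$, of $\alpha\otimes\alpha\otimes\nabla_Av$, and of $\alpha\otimes\alpha\otimes\alpha\otimes v$. So $\mathcal R(0)=0$, and on the unit ball (4.3) gives

$$|\mathcal R(\alpha)(v)-\mathcal R(\alpha')(v)|\le C(\|\alpha\|+\|\alpha'\|)\,\|\alpha-\alpha'\|\,\|v\| .$$

Proposition 5.1, estimate (4.4) and the contraction principle give a unique solution of (6.2) in a ball of radius $C\varepsilon_N$ in $\mathcal H_0$. The connection $A$ and the four constraints vary continuously with $\xi$, so the solution does too.

Equation (6.2) says that, for some $\mu$, (6.1) holds against all invariant test forms. By averaging over $\Gamma$, it holds against all test forms.

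Locally, (6.1) has the form $\Delta\alpha+c_1\cdot\nabla\alpha+c_2\cdot\alpha=\text{smooth}$, with $c_1\in L^4$ and $c_2\in L^2$. Fix $4/3<s<2$. On a small ball these coefficients have small norm. The Dirichlet problem for this linear operator is then invertible both from $H^1_0$ to $H^{-1}$ and from $W^{2,s}$ to $L^s$. Applying this to a cutoff of $\alpha$ gives $\alpha\in W^{2,s}$. The usual bootstrap gives smoothness. ∎

By (4.3), $\|F_B-F_A\|_2\le C\varepsilon_N$. Recall that $F_A=f\sigma$ for $\rho\ge2\delta$, that $f_\mp$ is bounded on $U_\pm$, and that $\rho^{-1}\in L^2$. Lemma 4.2(1) and (2) therefore give

$$\|\rho(F_B-f\sigma)\|_{L^2(S^4)}\to0,\qquad\|F_B^\mp-f_\mp\sigma\|_{L^2(U_\pm)}\to0.\tag{6.3}$$

In particular,

$$\|\rho F_B\|_2\le C,\qquad\|F_B^\mp\|_{L^2(U_\pm)}\le C.\tag{6.4}$$

## 7. Removing the multipliers

For a vector field $X$, define the *force*

$$\mathcal F(X)=(d_B^*F_B,\iota_XF_B).$$

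The Bianchi identity and integration by parts give

$$\mathcal F(X)=\int S^{ij}\nabla_iX_j,\tag{7.1}$$

where $S$ is the stress-energy tensor

$$S(u,v)=\langle\iota_uF_B,\iota_vF_B\rangle-\tfrac12|F_B|^2g(u,v)=2\langle\iota_uF_B^+,\iota_vF_B^-\rangle .$$

This tensor is symmetric and trace-free. So only the trace-free part of $\mathcal L_Xg$ contributes to (7.1).

Call $X$ *admissible* if it is smooth and $O(2)$-invariant, and $\mathcal L_Xg$ is a multiple of $g$ at every point of $\gamma_+\cup\gamma_-$.

Every vector $u\in\mathbb R^2$ at $z_\pm$ extends to an admissible field supported in $U_\pm$. Indeed, in the chart take

$$X=\beta(r/r_0)\Big(u+\sum_jy_jw_j\Big)$$

with constant vectors $w_j\in\mathbb R^4$. Along the knot, the $w_j$ can add to $\mathcal L_Xg$ any symmetric tensor with no $dt^2$ component. We can therefore make $\mathcal L_Xg$ a multiple of $g$ there. Then we average over $\tau$.

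Extend the vectors $u_1,u_2,u_3$ of §3.2 in this way, smoothly in $\xi$, to fields $X_1,X_2,X_3$. Let $X_4$ be the generator of the dilations of $\mathbb C^2$. It is conformal, so it is admissible and $\mathcal F(X_4)=0$. Because $u_3$ is not radial, the four pairs $(X_j(z_+),X_j(z_-))$ form a basis of $\mathbb R^2\times\mathbb R^2$.

**Lemma 7.1.** *As $N\to\infty$, uniformly on $\Xi$,*

$$\big(\mathcal F(X_1),\mathcal F(X_2),-\mathcal F(X_3)\big)\to16\pi^2\,\Theta .$$

*Proof.* Let $X$ be one of the $X_j$. The trace-free part of $\mathcal L_Xg$ is $O(\rho)$. On $U_\pm$, the integrand in (7.1) is thus a bounded bilinear expression in $\rho F_B^\pm$ and $F_B^\mp$. By (6.3),

$$\mathcal F(X)\to\int_US_f^{ij}\nabla_iX_j,$$

where $S_f$ is the stress-energy tensor of $f$.

Since $f$ is closed and coclosed, $S_f$ is divergence-free on $U$. The integral therefore equals

$$-\lim_{s\to0}\sum_\pm\int_{U_\pm\cap\{r=s\}}2\langle\iota_Xf_\mp,\iota_{\mathbf n}f_\pm\rangle,$$

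where $\mathbf n$ is the unit normal pointing away from the knot. These boundary integrals are conformally invariant, so by (4.1) their limits can be computed in the flat metric. By (3.3), $\iota_{\partial_r}f_\pm=\pm r^{-2}dt+O(r^{-1})$. The hypersurface $r=s$ has volume $8\pi^2s^2$. The limit is therefore

$$16\pi^2\big[f_+(X,K)(z_-)-f_-(X,K)(z_+)\big].\qquad∎$$

**Lemma 7.2.** *For large $N$, if $\mathcal F(X_1)=\mathcal F(X_2)=\mathcal F(X_3)=0$, then $B$ is Yang–Mills.*

*Proof.* Put $e=d_B^*F_B$. Since $d_B^*e=0$, equation (6.1) gives $\|e\|_2^2=(e,Y_\mu)$. Hence

$$\|e\|_2\le\|Y_\mu\|_2\le CN^{1/2}|\mu|.\tag{7.2}$$

It suffices to show that $\mu=0$.

Choose a linear combination $X$ of $X_1,\dots,X_4$, with coefficients $O(|\mu|)$, such that $X=\mu_\pm$ along $\gamma_\pm$. Then $\mathcal F(X)=0$. Define a function $\chi$, supported in the tubes, by

$$\chi=\pm\ell_\pm^2\,\beta(r/r_0)\,(\mu_\pm\cdot y)\quad\text{on }U_\pm .$$

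Then $\nabla\chi=\pm X$ along $\gamma_\pm$.

Put $w=\iota_{\nabla\chi}(*F_B)$. By the Bianchi identity, $w$ equals $*d_B(\chi F_B)$ up to sign. Since $d_Bd_B(\chi F_B)=\chi[F_B\wedge F_B]=0$, we have $d_B^*w=0$. So (6.1) gives

$$(e,w)=(Y_\mu,w).\tag{7.3}$$

Next,

$$\iota_XF_B-w=\iota_{X-\nabla\chi}F_B^++\iota_{X+\nabla\chi}F_B^- .$$

On $U_\pm$ we have $|X\mp\nabla\chi|\le C|\mu|\rho$. So (6.4) gives $\|\iota_XF_B-w\|_2\le C|\mu|$. Likewise $\|\iota_XF_B-\iota_{\mu_\pm}F_A\|_{L^2(U_\pm)}\le C|\mu|$. Combining these bounds with (7.2), (7.3) and (5.1),

$$\begin{aligned}0=(e,\iota_XF_B)&=(Y_\mu,w)+O(N^{1/2}|\mu|^2)\\&=\sum_\pm\int_{U_\pm}\langle Y_\mu,\iota_{\mu_\pm}F_A\rangle+O(N^{1/2}|\mu|^2)\ \ge\ (cN-CN^{1/2})|\mu|^2 .\end{aligned}$$

Thus $\mu=0$ for large $N$. ∎

By (7.1) and Proposition 6.1, the three forces are continuous in $\xi$. By Lemma 7.1 and Proposition 3.1, for large $N$ they define a map $\Xi\to\mathbb R^3$ of degree $\pm1$. This map has a zero. By Lemma 7.2, **at that value of $\xi$ the connection $B$ is a smooth Yang–Mills connection on $V$.**

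## 8. Charge and energy: proof of Theorem B

Let $\chi_\pm=\beta(r/r_0)$ on $U_\pm$. For a connection on $V$ put

$$W_\pm=\int\chi_\pm\langle F\wedge F\rangle=\int\chi_\pm\big(|F^+|^2-|F^-|^2\big).$$

We first compute $W_\pm(A)$. Replace $\delta$ in (4.2) by the fixed number $\delta_0=r_0/2$. This changes the connection only where $\chi_\pm=1$, so it does not change $W_\pm$, by Stokes' theorem.

On $r\ge\delta_0$, the curvature of the modified connection converges uniformly, by (2.1), to a form independent of $m_\pm$. On $r\le\delta_0$ the connection is $M_{m_\pm}$. Let $\phi=m\coth mr-1/r$ be the length of its Higgs field. The Bogomolny equation gives $|F_{M_m}|^2=\sum_j\partial_{y_j}^2(\phi^2)$ in the flat metric. Hence

$$\int_{r\le\delta_0}|F_{M_m}|^2=8\pi^2\delta_0^2\,(\phi^2)'(\delta_0)=16\pi^2(m-\delta_0^{-1})+o(1).$$

Taking the orientations of the two charts into account, we obtain

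$$W_\pm(A)=\pm16\pi^2m_\pm+w_\pm(\xi)+o(1),\tag{8.1}$$

where $w_\pm$ is bounded and independent of $m_+$ and $m_-$.

**The charge.** The remaining integral $\int(1-\chi_+-\chi_-)f\wedge f$ is also independent of $m_\pm$. The charge $k(V)$ does not depend on $\xi$, so we may compute it at one fixed $\xi$. By (8.1), the integer $k(V)-(m_+-m_-)$ converges as $N\to\infty$. Therefore there is a fixed integer $k_0$ such that, for large $N$,

$$k(V)=m_+-m_-+k_0.\tag{8.2}$$

**The energy.** We have

$$\langle F_B\wedge F_B\rangle-\langle F_A\wedge F_A\rangle=d\big\langle\alpha\wedge\big(2F_A+d_A\alpha+\tfrac13[\alpha\wedge\alpha]\big)\big\rangle .$$

Since $F_A$ is bounded on the support of $d\chi_\pm$, it follows that $W_\pm(B)=W_\pm(A)+O(\varepsilon_N)$. Together with (8.1) and (6.4), this gives

$$\|F_B^\pm\|_2^2=16\pi^2m_\pm+O(1).\tag{8.3}$$

Given large $n_\pm$ as in Theorem B, take $m_+=n_+-k_0$ and $m_-=n_-$. Their ratio lies in $[(2\Lambda)^{-1},2\Lambda]$. Equations (8.2) and (8.3) give the stated charge and energies. In particular both $F_B^+$ and $F_B^-$ are nonzero.

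**Concentration.** Pass to a subsequence along which $\xi$ and the probability measures $|F_B^\pm|^2d\mathrm{vol}/\|F_B^\pm\|_2^2$ converge. By (6.4) and (8.3), the limit measure is supported on the limiting knot $\gamma_\pm$. The measures are invariant under $R_{2\pi/N}$ and $N\to\infty$, so the limit is circle-invariant. It is therefore normalized arclength.

This proves Theorem B, and with it Theorem A. ∎

## 9. Cone Yang–Mills solutions

A change of sign gives solutions that keep the whole circle symmetry.

**Theorem C.** *For each $p\ge2$ and each large integer $m$, there is a smooth $SU(2)$ Yang–Mills connection on the round $S^4$ that is invariant under a lift of the circle action $R_t$ to $V$ and satisfies $\|F^\pm\|_2^2=16\pi^2m+O(1)$.*

*Proof.* Replace $f_-$ by $-f_-$. Then $\Psi_\pm^*f=f_0+O(r^{-1})$, and Lemma 4.1 gives $\sigma=n$ on both tubes. Take $m_+=m_-=m$ and $N=2m$. Translation by $s$ on either tube now corresponds to $\exp(ms\,\sigma\times)R_s$ for every $s$. So we may take $\Gamma=O(2)$.

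In Step 1 of Proposition 5.1 only the frequency $\nu=m$ occurs, and the estimate holds as before. The limiting forces in Lemma 7.1 change only by signs, so the degree is still $\pm1$. The rest of the proof is unchanged. ∎

The action is free on $\{z_1z_2\ne0\}$. There $g/|K|^2=g_3+\theta^2$, where $g_3$ is a metric on the three-dimensional quotient and $\theta$ is a connection form with $\zeta=d\theta\neq0$. Write a connection from Theorem C as $A'+\theta\,\Phi$. Then $(A',\Phi)$ is a critical point of the cone Yang–Mills functional

$$\|F_{A'}+\zeta\Phi\|^2+\|d_{A'}\Phi\|^2$$

of [TZ]. It satisfies neither of the duality equations $F_{A'}+\zeta\Phi=\pm*d_{A'}\Phi$.
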